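\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,fullpage,framed}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\TV}{d_{\mathrm{tv}}}
\newcommand{\KL}{d_{\mathrm{KL}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Lap}{Lap}

\title{A Tight Bound for Adversarially Robust $\ell_0$ Estimation\\ with Integer Linear Sketches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

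\begin{abstract}
A linear sketch that counts the nonzero coordinates of an integer vector can be made to fail by an adversary who chooses each input after seeing the earlier answers. Against an $r\times n$ integer matrix with polynomially bounded entries, Gribelyuk, Lin, Woodruff, Yu and Zhou gave an attack with $\tilde O(r^8)$ queries. Cohen, Nelson, Sarl\'os, Singhal and Stemmer lowered this to $O(r^2\log^2 n)$. Both attacks use queries with polynomially large coordinates.

We determine the number of queries up to a constant factor, for every bound $M\ge1$ on the query coordinates. For matrices with entries bounded by $\Delta\ge n$ it is
\[
\Theta\!\left(r^2\Big(1+\frac{\log\Delta}{\log\log(M+3)}\Big)^2\right),
\]
provided $n$ is at least a large constant times the square root of this quantity. In the polynomial setting the answer is therefore $\Theta((r\log n/\log\log n)^2)$. For linear sketches of $s$ bits over arbitrary abelian groups it is $\Theta((s/\log\log(M+3))^2)$. Our attack runs in polynomial time, handles every constant gap, drives the error probability to $1/2-\eps$, and works even with queries in $\{-1,0,1\}^n$. A second attack achieves the same optimal bound against estimators that have unlimited memory and know the query distribution, once $M$ is polylogarithmic in the size of the sketch.
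\end{abstract}

\section{Introduction}

A turnstile streaming algorithm receives increments and decrements to the coordinates of a vector $x\in\ZZ^n$ and must estimate a statistic of $x$ in little space. The standard solution is a linear sketch: choose a random matrix $A$ with few rows, maintain $Ax$, and compute each estimate from $Ax$. For the number of distinct elements $\|x\|_0=|\{i:x_i\ne0\}|$, a sketch of polylogarithmic size gives a constant-factor approximation~\cite{KNW10}.

\paragraph{The adversarially robust streaming model.}
This guarantee assumes that the input is independent of $A$. The assumption fails when the source of the updates can see the estimates, since every estimate reveals something about $A$. In the model of Ben-Eliezer, Jayaram, Woodruff and Yogev~\cite{BJWY22}, an adversary chooses the updates as a function of all earlier outputs. When deletions are allowed, it can move from any vector to any other in $n$ updates. Against a linear sketch, the game is thus a sequence of adaptively chosen query vectors. Nonlinear algorithms can estimate $\ell_0$ robustly in polylogarithmic space~\cite{GLWYZ26}, but linearity is what allows sketches computed at different places and times to be added and subtracted. We ask how long a linear sketch can last.

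\paragraph{Attacks on linear sketches.}
Hardt and Woodruff~\cite{HW13} broke every real linear sketch for $\ell_2$ with polynomially many queries, and their result was lifted to integer inputs in~\cite{GLWYZ25}. Over the reals, a nearly quadratic number of queries is now known to suffice~\cite{ACS25,CS26}.

For $\ell_0$, the first attack is due to Gribelyuk, Lin, Woodruff, Yu and Zhou~\cite{GLWYZ24}. Their main theorem breaks any $A\in\ZZ^{r\times n}$ with polynomially bounded entries in $\tilde O(r^8)$ queries, for one particular constant gap. The best bound so far is in the current version of the paper of Cohen, Nelson, Sarl\'os, Singhal and Stemmer~\cite{CNSSS}. At constant accuracy, their attack uses $O(r^2)$ queries over the reals and over finite fields, and $O(r^2\log^2(2r\Delta))$ queries against integer matrices with entries bounded by $\Delta$. Defenses based on differential privacy or subsampling~\cite{HKMMS20,Bla23} match this up to logarithmic factors.

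Over the integers, these results do not say whether the extra logarithms are necessary. They also use queries with polynomially large coordinates, whereas many inputs have small ones. For instance, the difference of two sets is a vector in $\{-1,0,1\}^n$. We therefore study the following question.
\begin{quote}
\emph{How many adaptive queries does it take to break an integer linear sketch for $\ell_0$, and how does the answer depend on the magnitude of the queries?}
\end{quote}

\subsection{Our Results}

Throughout, $0<\alpha<\beta<1$ and $\eps>0$ are arbitrary constants, and queries lie in $\{-M,\dots,M\}^n$ for an integer $M\ge1$. We put
\[
L=\lfloor\log_2(M+3)\rfloor\ge2,\qquad \lambda=\log L=\Theta(\log\log(M+3)).
\]

\begin{definition}[$\ell_0$ gap problem]
An answer $a\in\{-1,+1\}$ to a query $x$ is \emph{wrong} if $a=+1$ and $\|x\|_0\le\alpha n$, or if $a=-1$ and $\|x\|_0\ge\beta n$.
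\end{definition}

\begin{definition}[Linear sketch]
A \emph{linear sketch} is a homomorphism $\varphi$ from $\ZZ^n$ to an abelian group $G$. It has \emph{$s$ bits} if it takes at most $2^s$ values on $\{-M,\dots,M\}^n$. An \emph{estimator} is a fixed rule $f$ that answers a query $x$ from $\varphi(x)$ and fresh random coins. The pair $(\varphi,f)$ is chosen in advance, possibly at random, and is hidden from the adversary.
\end{definition}

This includes the model of~\cite{GLWYZ24}, where $\varphi(x)=Ax$. Our main result is the following attack.

\begin{theorem}[Informal version of Theorem~\ref{thm:main}]\label{thm:i1}
Let $k=r(1+\log(n\Delta)/\lambda)$ for an $r\times n$ integer matrix with entries bounded by $\Delta$, or let $k=1+s/\lambda$ for an $s$-bit linear sketch. If $n\ge Ck$ for a suitable constant $C$, then a polynomial-time adversary makes $O(k^2)$ queries and, with probability $1-\eps$, outputs a distribution on which the estimator is wrong with probability at least $1/2-\eps$.
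\end{theorem}

\begin{theorem}[Informal version of Theorem~\ref{thm:sketch}]\label{thm:i2}
There are integer matrices with $r$ rows and entries bounded by $\Delta$ that withstand $\Omega(r^2(1+\log\Delta/\lambda)^2)$ adaptive queries. There are $s$-bit linear sketches that withstand $\Omega((s/\lambda)^2)$ adaptive queries.
\end{theorem}

The two theorems match for $s$-bit sketches, and for matrices whenever $\Delta\ge n^{\Omega(1)}$. In the setting of~\cite{GLWYZ24}, where $\Delta$ and $M$ are $n^{\Theta(1)}$, the number of queries is
\[
\Theta\big((r\log n/\log\log n)^2\big).
\]
So the integer bound of~\cite{CNSSS} can be improved, while their $O(r^2)$ bound over fields does not extend to the integers.

Two other features of Theorem~\ref{thm:i1} are best possible. A coin toss is wrong with probability at most $1/2$. Also, the alphabet $\{-1,0,1\}$ cannot be reduced to $\{0,1\}$, where a single row of ones computes $\|x\|_0$. On $\{-1,0,1\}^n$ all frequency moments coincide, so one attack with $O(s^2)$ queries breaks every $s$-bit linear sketch that approximates any moment within a constant factor.

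Earlier work~\cite{CNSSS,CS26} also considers a stronger opponent, the \emph{informed responder}. It remembers the whole interaction and knows the distribution of the next query. Our bound extends to this model with polylogarithmic query coordinates.

\begin{theorem}[Informal version of Theorem~\ref{thm:informed}]\label{thm:i3}
If $M\ge C\log^2k$, then $O(k^2)$ queries force any informed responder to be wrong on a $1/2-\eps$ fraction of them. For every $M\ge C$, the same is achieved against $s$-bit sketches with $O(s^{2+C/M})$ queries, when $n\ge Cs^{1+C/M}$.
\end{theorem}

We do not know whether the term $C/M$ in the exponent is necessary for informed responders. Unlike~\cite{CNSSS}, we treat only constant gaps and do not track the dependence on the accuracy.

\subsection{Technical Overview}

\paragraph{The source of $\log\log M$.}
To test whether a coordinate is zero, it is enough to store it modulo a random prime of size $\poly(\log M)$~\cite{KNW10}. This takes $O(\lambda)$ bits, and a corresponding factor is known to be necessary in the oblivious model~\cite{DMWY}. By Chinese remaindering, one integer row can hold about $\log\Delta/\lambda$ such residues. A sketch can thus test $k$ random coordinates, and a sample of size $k$ supports $\Omega(k^2)$ adaptive queries. The attack has to show that no sketch can do better than this.

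\paragraph{Significant coordinates.}
As in~\cite{GLWYZ24}, we separate the few coordinates about which the sketch is informative from the rest. As in~\cite{CNSSS}, we use a \emph{mask} of coordinates that are always switched on. Our mask is a random set, chosen once and filled with independent noise. Let $Z$ be the sketch of this noise. Suppose that adding a coordinate, with column $c$, to the mask would raise the entropy of $Z$ by much less than $\lambda$. We show that $Z$ then overlaps noticeably with $Z+jc$ for some $j<\sqrt L$. Adding up many copies of the noise turns this overlap into near invariance under the shift $Qc$, where $Q=\lfloor\sqrt L\rfloor!$. Thus, outside $O(s/\lambda)$ coordinates, the mask hides the difference between $0$ and $Q$.

\paragraph{Description of the attack.}
For small $M$, the remaining coordinates are only weakly hidden, and together they may reveal $\|x\|_0$. Moment matching, the remedy of~\cite{GLWYZ24}, is impossible on $\{-1,0,1\}$, where the second moment determines the probability of zero. We instead take queries of the form $Q(u'-u)$ outside the mask, where $u$ is a fixed random bit string. The estimator depends on $u$ only through one group element, which carries little information about $u$.

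We let $u$ record the signs of the first column of a Gaussian matrix $Y$ with two columns. We obtain $u'$ by rotating $Y$ through a random angle in $[0,\pi]$, adding noise, and taking signs. At angle $0$ the query is sparse, and at angle $\pi$ it is dense. After each answer, we move $Y$ by a small multiple of the noise times the answer. Such signed noise also drives the $\ell_2$ attacks of~\cite{ACS25,CS26}. Our potential is the relative entropy of the law of $Y$, given the group element, with respect to the Gaussian measure. This is the usual potential in the study of Langevin diffusions. It starts at $O(k)$, and it falls by $\Omega(1/k)$ per query while the estimator tells the two ends apart. The main technical point is that $Y$ stays near its starting value, so that the two ends remain sparse and dense. We ensure this by rotating along a logarithmic spiral.

\paragraph{Informed responders.}
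An informed responder knows $u$, so here we return to moment matching and fingerprinting codes. If two laws have $K-1$ equal moments, their difference is a $K$-th finite difference of a signed measure. Each of the $K$ differences can be applied to its own copy of $Z$. This gives a total variation bound that is exponentially small in $K$. Hence $O(\log k)$ moments suffice, in place of the $O(r\log n)$ used in~\cite{GLWYZ24}.

\section{Preliminaries}

Logarithms are natural unless a base is shown. For matrices, $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ are the Frobenius inner product and norm. We assume that $\eps$ is small. The following parameter covers both rows and bits.

\begin{definition}[Width]
A linear sketch has \emph{width at most $k$} if it takes at most $L^k$ values on $\{0,\dots,L-1\}^n$.
\end{definition}

Since $L-1\le M$, an $s$-bit sketch has width at most $s/\lambda$. An integer row with entries bounded by $\Delta\ge1$ takes at most $n\Delta L$ values on this box. So a matrix with $r$ such rows has width at most $r(1+\log(n\Delta)/\lambda)$.

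\subsection{Preliminaries from Information Theory}

We use the chain rule, the data-processing inequality, Fano's inequality, and the following standard facts.

\begin{fact}\label{f:sum}
If $U_1,\dots,U_d$ are independent, then $I(U;X)\le\sum_iI(U_i;X\mid U_{-i})$.
\end{fact}

\begin{fact}\label{f:bit}
Let $U$ be a random bit and let $X$ have law $P_U$ given $U$. Then $I(U;X)\le\sum_x(\sqrt{P_0(x)}-\sqrt{P_1(x)})^2$. If $U$ is uniform, then also $\frac12\TV(P_0,P_1)^2\le I(U;X)\le\TV(P_0,P_1)$.
\end{fact}

\begin{fact}\label{f:event}
For distributions $P,P^*$ and an event $E$, we have $P(E)\log(1/P^*(E))\le\KL(P\|P^*)+\log2$.
\end{fact}

We also use the Gaussian Poincar\'e inequality: if $V$ has independent $N(0,b^2)$ entries and $\rho$ is smooth, then $\operatorname{Var}\rho(V)\le b^2\,\E\|\nabla\rho(V)\|^2$.

\section{Pre-processing the Sketch}\label{sec:pre}

We first shrink the universe. Put $\gamma=\min\{\alpha,1-\beta\}/2<1/4$. For $N\le n$, split $[n]$ into $N$ blocks of size at most $2n/N$, and use only queries that are constant on each block. This defines a linear sketch on $\ZZ^N$, again called $\varphi$, whose width is no larger. Call $x\in\ZZ^N$ \emph{sparse} if it has at most $\gamma N$ nonzero coordinates, and \emph{dense} if it has at most $\gamma N$ zero coordinates. The answer $+1$ is wrong on sparse queries, and $-1$ is wrong on dense ones.

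Let $c_i=\varphi(e_i)$ for $i\in[N]$. The \emph{mask} $J$ is a uniformly random subset of $[N]$ of size $m=\lfloor\gamma N/2\rfloor$. The other $d=N-m\ge N/2$ coordinates are \emph{free}. Given a distribution $\nu$ on the integers, let
\[
Z=\sum_{j\in J}z_jc_j,\qquad z_j\sim\nu\text{ independently}.
\]
For an integer $Q\ge1$ and $\delta>0$, a free coordinate $i$ is \emph{significant} if $\TV(Z,Z+Qc_i)>\delta$, where the laws are taken for fixed $J$. Let $\calS=\calS(J)$ be the set of significant coordinates. The adversary never needs to compute it.

\begin{lemma}\label{lem:mask}
Suppose that $\varphi$ has width at most $k$.
\begin{enumerate}
\item[(a)] If $Q=1$ and $\nu$ is uniform on $\{0,1\}$, then $\E|\calS|\le4k\lambda/(\gamma\delta^2)$ for every $\delta>0$.
\item[(b)] If $M$ exceeds an absolute constant $M_0$, then there are $Q\le\sqrt M$ and $\nu$ supported on $[0,\sqrt M]$, depending only on $M$, such that $\E|\calS|\le24k/\gamma$ for every $\delta\ge M^{-1/5}$.
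\end{enumerate}
\end{lemma}

\subsection{Bounding the Number of Significant Coordinates}

Fix an integer $2\le b\le L$. Let $U_1,\dots,U_N$ be independent and uniform on $\{0,\dots,b-1\}$. For a fixed set $B\subseteq[N]$ and $i\notin B$, put
\[
X_B=\sum_{j\in B}U_jc_j,\qquad I_i(B)=I(U_i;X_B+U_ic_i)=H(X_{B\cup\{i\}})-H(X_B).
\]
The first step uses the submodularity of the entropy of independent sums (see~\cite{Mad08}).

\begin{lemma}\label{lem:entropy}
$\E\sum_{i\notin J}I_i(J)\le2k\lambda/\gamma$.
\end{lemma}
\begin{proof}
Let $h_j$ be the mean of $I_i(B)$ over a random $j$-set $B$ and a random $i\notin B$. Enlarging $B$ adds independent noise, so $h_j$ is nonincreasing by data processing. The sum $h_0+\dots+h_m$ is the mean entropy of $X_B$ over sets of size $m+1$, which is at most $\log L^k=k\lambda$. Hence $d\,h_m\le Nk\lambda/(m+1)\le2k\lambda/\gamma$.
\end{proof}

The second step turns a small entropy increment into an approximate period. It extracts a Bernoulli component from the noise, as in Mineka's coupling~\cite{Min73}.

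\begin{lemma}\label{lem:period}
Let $b\ge16$ and suppose that $I_i(B)<\frac14\log b$. If $Z$ is the sum of $t$ independent copies of $X_B$, then
\[
\TV(Z,Z+b!\,c_i)\le b!\sqrt{2b/(t+1)}.
\]
\end{lemma}
\begin{proof}
Let $\mu$ be the law of $X_B$, and let $\omega_j=\sum_y\min\{\mu(y),\mu(y+jc_i)\}$. Suppose that $\omega_j<1/(2b)$ for all $1\le j<b$. Given $U_i=u$, maximum-likelihood decoding of $U_i$ from $X_B+U_ic_i$ fails with probability at most $\sum_{u'\ne u}\omega_{|u-u'|}<1/2$. Fano's inequality then gives $I_i(B)\ge\frac12\log b-\log2\ge\frac14\log b$, a contradiction. So we can fix $1\le j<b$ with $\omega=\omega_j\ge1/(2b)$.

The measure $\mu'(y)=\min\{\mu(y),\mu(y+jc_i)\}$ has mass $\omega$ and satisfies $\mu(y)\ge\frac12(\mu'(y)+\mu'(y-jc_i))$. We can therefore sample $X_B$ so that, with probability $\omega$, it is a draw from $\mu'/\omega$ plus $jc_i$ times an independent fair bit. Let $K\sim\mathrm{Bin}(t,\omega)$ be the number of the $t$ copies that are sampled this way. Given everything except the fair bits, $Z$ is a constant plus $\mathrm{Bin}(K,\frac12)\cdot jc_i$. The distance between $\mathrm{Bin}(K,\frac12)$ and its shift by one equals its largest atom, which is at most $(K+1)^{-1/2}$. Hence
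\[
\TV(Z,Z+jc_i)\le\Big(\E\frac1{K+1}\Big)^{1/2}\le\frac1{\sqrt{\omega(t+1)}}.
\]
Since $j$ divides $b!$, the triangle inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mask}]
For (a), take $b=2$. By Fact~\ref{f:bit}, every significant $i$ has $I_i(J)\ge\delta^2/2$. Now apply Lemma~\ref{lem:entropy}.

For (b), take $b=\lfloor\sqrt L\rfloor$, $Q=b!$ and $t=\lfloor\sqrt M/b\rfloor$. Let $\nu$ be the law of a sum of $t$ independent uniform elements of $\{0,\dots,b-1\}$. We have $bQ=\exp(O(\sqrt{\log M}\log\log M))$. So for large $M$ we have $b\ge16$, $\log b\ge\lambda/3$, $Q\le\sqrt M$, and
\[
Q\sqrt{2b/(t+1)}\le\sqrt2\,bQM^{-1/4}\le M^{-1/5}.
\]
By Lemma~\ref{lem:period}, every significant $i$ has $I_i(J)\ge\frac14\log b\ge\lambda/12$. Apply Lemma~\ref{lem:entropy} again.
\end{proof}

\section{Attack Against Linear Sketches}

\begin{theorem}\label{thm:main}
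For all $0<\alpha<\beta<1$ and $\eps>0$ there is a constant $C$ with the following property. For all $M\ge1$, $k\ge1$ and $n\ge Ck$, there is a randomized adversary that makes at most $Ck^2$ queries in $\{-M,\dots,M\}^n$. Against every linear sketch of width at most $k$ and every estimator, with probability at least $1-\eps$ it outputs a sampler for a distribution on $\{-M,\dots,M\}^n$ on which the estimator is wrong with probability at least $1/2-\eps$.

The adversary runs in $\poly(n,\log M)$ time, counting real arithmetic and draws from standard distributions at unit cost.
\end{theorem}

\subsection{Construction and Analysis Overview}

Fix $\varphi$ and $f$, and put $\kappa=(\eps\gamma/162)^3$. In this section, the constants in $O(\cdot)$ depend only on $\kappa$. We will choose small constants $\theta,\eta_0\in(0,1)$ in terms of $\kappa$ and $\eps$, and we put $\delta=\eps\theta/(8\pi)$.

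If $M>M_0$ and $M^{-1/5}\le\delta$, take $Q$ and $\nu$ from Lemma~\ref{lem:mask}(b). Otherwise $\lambda$ is bounded by a constant, and we take them from Lemma~\ref{lem:mask}(a). In both cases $\E|\calS|$ is at most a constant times $k$. We can thus take $N=\lceil C_1k\rceil$, for a large constant $C_1$, so that
\begin{equation}\label{eq:S}
\E|\calS|\le\delta N.
\end{equation}
Let $\eta=\eta_0/d$ and $T=\lceil\theta d/\eta\rceil$. For large $C_1$ we have $\theta d\le\eta T\le2\theta d$.

Let $R$ be the counterclockwise rotation of $\RR^2$ by a right angle, and let $\Lambda=R-\kappa I$. For $\tau\in[0,\pi]$ define
\[
\zeta=e^{-\kappa(1+\tau)}\begin{pmatrix}\cos\tau\\ \sin\tau\end{pmatrix},\qquad
\sigma=\sqrt{1-\|\zeta\|^2},\qquad v=-\frac{\Lambda\zeta}{\sigma},\qquad q=\frac{\ip v\zeta}{\sigma}.
\]
The quantities $1/\sigma$, $\|v\|$ and $|q|$ are all $O(1)$. The derivatives in $\tau$ satisfy
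\begin{equation}\label{eq:spiral}
\zeta'=\Lambda\zeta=-\sigma v,\qquad \sigma'=q\sigma,\qquad(\sigma^2)'=2\kappa\|\zeta\|^2.
\end{equation}
Figure~\ref{fig:attack} describes one run of the attack. Its queries lie in $\{-M,\dots,M\}^N$.

\begin{figure}[ht]
\begin{framed}
\begin{enumerate}
\item Draw the mask $J$ and values $z_j\sim\nu$ for $j\in J$. Index the free coordinates by $[d]$.
\item Draw $Y_0\in\RR^{d\times2}$ with independent $N(0,1)$ entries. Let $y$ be its first column, and let $u_i=\one[y_i>0]$.
\item For $w\in\RR^d$, let $x(w)$ have value $z_j$ at $j\in J$, and value $Q(\one[w_i>0]-u_i)$ at a free coordinate $i$.
\item For $t=0,\dots,T-1$:
\begin{enumerate}
\item Draw $\tau$ uniformly from $[0,\pi]$, and draw independent $g,\tilde g\sim N(0,I_d)$.
\item Query $x(w)$ for $w=Y_t\zeta+\sigma g$, and receive $a\in\{-1,+1\}$.
\item Set $Y_{t+1}=Y_t+\eta aV$, where $V=gv^\top+\tilde g(Rv)^\top$.
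\end{enumerate}
\item Draw $t$ uniformly from $\{0,\dots,T-1\}$. Output the law $D$ of $x(Y_t\zeta+\sigma g)$, where $\tau$ is uniform on $\{0,\pi\}$ and $g\sim N(0,I_d)$.
\end{enumerate}
\end{framed}
\caption{One run of the attack. The values $J$, $z$ and $u$ stay fixed during the run.}\label{fig:attack}
\end{figure}

Put $\Xi=Z-Q\sum_iu_ic_i$, where the sum is over the free coordinates. By linearity,
\[
\varphi(x(w))=\Xi+Q\sum_i\one[w_i>0]\,c_i.
\]
So the function $F:\RR^d\to[-1,1]$ that gives the expected answer to $x(w)$ is determined by $(J,\Xi)$. Given $(J,\Xi)$, the sequence $(Y_t)$ is a Markov chain whose transitions depend only on $F$. Define
\[
F_\tau(Y)=\E_gF(Y\zeta+\sigma g),\qquad\Phi(Y)=\frac1\pi\int_0^\pi F_\tau(Y)\,d\tau.
\]
The analysis has two parts.
\begin{itemize}
\item \textbf{Soundness:} whatever the answers are, the queries at $\tau=0$ stay sparse and those at $\tau=\pi$ stay dense.
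\item \textbf{Completeness:} the estimator's advantage $F_\pi(Y_t)-F_0(Y_t)$ is at most $\eps$ on average.
\end{itemize}
Both parts use the following identities, in which $\Lap$ is the Laplacian.

\begin{lemma}\label{lem:smooth}
Fix $F$. The derivatives of $F_\tau$ and $\Phi$ in $Y$, of order at most four, have operator norm $O(1)$. For fixed $Y$ and $\tau$, if $a$ is the answer to $x(Y\zeta+\sigma g)$, then
\begin{align}
\nabla F_\tau(Y)&=\sigma^{-1}\E[ag]\,\zeta^\top,\label{eq:grad}\\
\partial_\tau F_\tau(Y)&=-\E\big[a\big(\ip g{Yv}-q(\|g\|^2-d)\big)\big],\label{eq:score}\\
\partial_\tau F_\tau(Y)&=\ip{\nabla F_\tau(Y)}{Y\Lambda}+\kappa\Lap F_\tau(Y).\label{eq:heat}
\end{align}
\end{lemma}
\begin{proof}
Write $F_\tau(Y)=h(Y\zeta,\sigma^2)$, where $h(p,\sigma^2)=\E F(p+\sigma g)$. We differentiate the Gaussian density under the integral. A $j$-th derivative of $h$ in $p$ along unit vectors is $\sigma^{-j}$ times the expectation of $F$ against a Hermite polynomial of degree $j$ in at most $j$ standard Gaussians. Since $|F|\le1$ and $\|\zeta\|\le1$, this gives the bounds on the derivatives. In particular,
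\[
\nabla_ph=\sigma^{-1}\E[ag],\qquad\partial_\sigma h=\sigma^{-1}\E[a(\|g\|^2-d)].
\]
The chain rule and \eqref{eq:spiral} give \eqref{eq:grad} and \eqref{eq:score}. For \eqref{eq:heat}, use the heat equation $\partial h/\partial(\sigma^2)=\frac12\Lap h$, the identity $\Lap F_\tau=\|\zeta\|^2\Lap h$, and \eqref{eq:spiral}.
\end{proof}

\subsection{Soundness}

The inward slope $\kappa$ of the spiral gives the drift of $Y_t$ a component along $\nabla\Phi$. Since $|\Phi|\le1$, this limits how far $Y_t$ can move.

\begin{lemma}\label{lem:move}
If $\theta$ is small enough in terms of $\kappa$, then $\E\|Y_t-Y_0\|^2\le\kappa d$ for all $t\le T$.
\end{lemma}
\begin{proof}
Condition on $(J,\Xi)$ and on the history up to $Y_t=Y$. By \eqref{eq:grad} and the definition of $v$,
\begin{equation}\label{eq:drift}
\E[aV]=-\nabla\Phi(Y)\Lambda^\top,\qquad\text{and so}\qquad\ip{\nabla\Phi(Y)}{\E[aV]}=\kappa\|\nabla\Phi(Y)\|^2,
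\end{equation}
because $R$ is antisymmetric. Averaging \eqref{eq:heat} over $\tau$ and using $|F_\pi-F_0|\le2$ gives
\begin{equation}\label{eq:lap}
|\Lap\Phi(Y)|=O(1+\|Y\|\,\|\nabla\Phi(Y)\|).
\end{equation}

Now also fix $\tau$. The entries of $V$ are independent $N(0,\|v\|^2)$ variables. Let $e(V)$ and $o(V)$ be the even and odd parts of $V\mapsto\Phi(Y+\eta V)$. Then $\Phi(Y_{t+1})=e(V)+a\,o(V)$. By Taylor's theorem,
\[
\E\,e(V)=\Phi(Y)+\tfrac12\eta^2\|v\|^2\Lap\Phi(Y)+O(\eta^4d^2).
\]
The remainder $\rho(V)=o(V)-\eta\ip{\nabla\Phi(Y)}V$ is odd, so it has mean zero. Its gradient
\[
\nabla\rho(V)=\tfrac\eta2\big(\nabla\Phi(Y+\eta V)+\nabla\Phi(Y-\eta V)-2\nabla\Phi(Y)\big)
\]
has norm $O(\eta^3\|V\|^2)$. The Poincar\'e inequality gives $\E|\rho(V)|=O(\eta^3d)$. Since $\eta d\le1$, both error terms are $O(\eta^2)$. We average over $\tau$ and apply \eqref{eq:drift}, \eqref{eq:lap} and the AM--GM inequality:
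\begin{align*}
\E\,\Phi(Y_{t+1})-\Phi(Y)&\ge\eta\kappa\|\nabla\Phi(Y)\|^2-O(\eta^2)\big(1+\|Y\|\,\|\nabla\Phi(Y)\|\big)\\
&\ge\tfrac12\eta\kappa\|\nabla\Phi(Y)\|^2-O(\eta^2+\eta^3\|Y\|^2).
\end{align*}

Remove the conditioning, and let $W=\max_{t\le T}\E\|Y_t-Y_0\|^2$, which is finite. We have $\E\|Y_t\|^2\le4d+2W$, $\eta^2T\le2$ and $\eta^3T\le2/d$. Summing the last inequality over $t$ and using $|\Phi|\le1$, we get
\[
\eta\sum_{t<T}\E\|\nabla\Phi(Y_t)\|^2=O(1+W/d).
\]
Finally, $Y_t-Y_0$ is a martingale plus $\eta$ times the sum of the drifts \eqref{eq:drift}. Each martingale increment has second moment $O(\eta^2d)$. Applying Cauchy--Schwarz to the drifts,
\[
W\le O(\eta^2Td)+O(\eta T)\cdot\eta\sum_{t<T}\E\|\nabla\Phi(Y_t)\|^2=O(\theta d+\theta W).
\]
For small $\theta$, this gives $W=O(\theta d)\le\kappa d$.
\end{proof}

\begin{lemma}[Soundness]\label{lem:sound}
Fix $t\le T$. At $\tau=0$, the query $x(Y_t\zeta+\sigma g)$ is sparse with probability at least $1-\eps$. At $\tau=\pi$, it is dense with probability at least $1-\eps$. The probabilities are over the run and a fresh $g$.
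\end{lemma}
\begin{proof}
Let $w=Y_t\zeta+\sigma g$. Put $\bar w=w$ if $\tau=0$, and $\bar w=-w$ if $\tau=\pi$. In both cases,
\[
\bar w-y=\|\zeta\|\,(Y_t-Y_0)e_1-(1-\|\zeta\|)\,y\pm\sigma g.
\]
We have $1-\|\zeta\|\le(1+\pi)\kappa$ and $\sigma^2\le2(1+\pi)\kappa$, so Lemma~\ref{lem:move} gives $\E\|\bar w-y\|^2\le80\kappa d$. If $\bar w_i$ and $y_i$ have different signs, then $|y_i|\le\kappa^{1/3}$ or $|\bar w_i-y_i|\ge\kappa^{1/3}$. The expected number of such $i$ is therefore at most $81\kappa^{1/3}d\le\eps\gamma N/2$. With probability at least $1-\eps$, there are at most $\gamma N/2$ of them. These are the nonzero free coordinates when $\tau=0$, and the zero free coordinates when $\tau=\pi$. The mask adds at most $\gamma N/2$ coordinates.
\end{proof}

\subsection{Completeness}

Let $\Gamma$ be the standard Gaussian measure on $\RR^{d\times2}$. We first bound the initial value of the potential.

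\begin{lemma}\label{lem:info}
$I(Y_0;J,\Xi)\le2\delta N$.
\end{lemma}
\begin{proof}
The mask is independent of $Y_0$, and $\Xi$ depends on $Y_0$ only through $u$. By Facts~\ref{f:sum} and~\ref{f:bit},
\[
I(Y_0;J,\Xi)=I(u;\Xi\mid J)\le\sum_{i\in[d]}I(u_i;\Xi\mid u_{-i},J)\le\E\sum_{i\notin J}\TV(Z,Z-Qc_i).
\]
By translation invariance, the right side is at most $\E|\calS|+\delta N$. Now use \eqref{eq:S}.
\end{proof}

\begin{lemma}\label{lem:step}
Fix $F$, and let $\eta_0$ be small enough in terms of $\kappa$. Suppose that $Y\sim\mu$ has finite second moment and that $\KL(\mu\|\Gamma)<\infty$. Then the law $\mu^+$ after one step of the chain satisfies
\[
\KL(\mu^+\|\Gamma)\le\KL(\mu\|\Gamma)-\frac\eta\pi\,\E[F_\pi(Y)-F_0(Y)]+O(\eta^2d).
\]
\end{lemma}
\begin{proof}
Fix $\tau$. Let $P$ be the joint law of $(Y,w,a)$ when $Y\sim\mu$, and let $P^*$ be this law when $Y\sim\Gamma$. Then $\KL(P\|P^*)=\KL(\mu\|\Gamma)$. The density of $P^*$ is proportional to
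\[
\exp\big(-\tfrac12\|Y\|^2-\tfrac12\|g\|^2\big)\Pr[a\mid w],\qquad\text{where }g=(w-Y\zeta)/\sigma.
\]
Consider the map $\Psi$ that fixes $w$ and $a$ and sends $Y$ to
\[
\hat Y=Y+\eta agv^\top=Y\big(I-\eta a\sigma^{-1}\zeta v^\top\big)+\eta a\sigma^{-1}wv^\top.
\]
We may assume that $|\eta q|\le1/2$. Then $\Psi$ is a bijection with Jacobian $(1-\eta aq)^d$, and it replaces $g$ by $(1-\eta aq)g$. Write $\Psi P$ for the image of $P$. By a change of variables,
\begin{align*}
\KL(\Psi P\|P^*)-\KL(P\|P^*)
&=\E\Big[\frac{\|\hat Y\|^2-\|Y\|^2}2+\frac{(1-\eta aq)^2-1}2\|g\|^2-d\log(1-\eta aq)\Big]\\
&=\eta\,\E\big[a\big(\ip g{Yv}-q(\|g\|^2-d)\big)\big]+O(\eta^2d)\\
&=-\eta\,\E\,\partial_\tau F_\tau(Y)+O(\eta^2d),
\end{align*}
where the last line is \eqref{eq:score}. By data processing, the divergence of the law of $\hat Y$ from $\Gamma$ is at most $\KL(\Psi P\|P^*)$.

The step ends by adding $\eta a\tilde g(Rv)^\top$, which is centered and independent of $\hat Y$. Up to an additive constant, divergence from $\Gamma$ is half the second moment minus the differential entropy. The addition raises the second moment by $O(\eta^2d)$ and does not lower the entropy. The lemma follows by averaging over $\tau$, since divergence is convex.
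\end{proof}

\begin{lemma}[Completeness]\label{lem:complete}
If $\eta_0$ is small enough, then $\frac1T\sum_{t<T}\E[F_\pi(Y_t)-F_0(Y_t)]\le\eps$.
\end{lemma}
\begin{proof}
Let $\mu_t$ be the law of $Y_t$ given $(J,\Xi)$. The density of $\mu_0$ with respect to $\Gamma$ is at most $2^d$, so Lemma~\ref{lem:step} applies to every $\mu_t$ by induction. We have $\E\,\KL(\mu_0\|\Gamma)=I(Y_0;J,\Xi)\le2\delta N$ and $\KL(\mu_T\|\Gamma)\ge0$. Summing over the steps gives
\[
\frac1T\sum_{t<T}\E[F_\pi(Y_t)-F_0(Y_t)]\le\frac{2\pi\delta N}{\eta T}+O(\eta d)\le\frac{4\pi\delta}\theta+O(\eta_0)\le\eps.\qedhere
\]
\end{proof}

\subsection{Proof of Our Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathrm{err}(D)$ be the probability of a wrong answer on the output $D$ of one run. Under $D$, the probability that $(\tau,a)$ is $(0,+1)$ or $(\pi,-1)$ equals $\frac12-\frac14(F_\pi(Y_t)-F_0(Y_t))$. Such an answer is wrong if the query is sparse or dense, respectively. Lemmas~\ref{lem:sound} and~\ref{lem:complete} give $\E\,\mathrm{err}(D)\ge\frac12-2\eps$. Since $\mathrm{err}(D)\le1$, we have $\mathrm{err}(D)\ge\frac12-3\eps$ with probability at least $\eps$.

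Perform $\lceil\eps^{-1}\log(2/\eps)\rceil$ independent runs. With probability at least $1-\eps/2$, one of them has error at least $\frac12-3\eps$. The adversary can recognize wrong answers. So a constant number of further queries estimates all the errors to within $\eps$, with probability at least $1-\eps/2$. The distribution with the largest estimate then has error at least $\frac12-5\eps$. We replace $\eps$ by $\eps/5$.

Each run makes $T=\lceil\theta d^2/\eta_0\rceil$ queries, which is at most a constant times $k^2$. Each step takes $O(n)$ operations, and a sample from $\nu$ takes at most $L$ binomial draws.
\end{proof}

\begin{remark}
Suppose that a matrix must approximate $\|x\|_0$ within a constant factor on all inputs. Then the adversary can work on the first $\lceil Ck\rceil$ coordinates and leave the rest at zero. For a large constant $C'$, the value $k=C'r(1+\log(2r\Delta)/\lambda)$ bounds the width of this submatrix. So for this task $\log(n\Delta)$ can be replaced by $\log(2r\Delta)$, as in~\cite{CNSSS}.
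\end{remark}

\section{Constructing a Matching Sketch}

In this section, implicit constants depend only on $\alpha$ and $\beta$.

\begin{theorem}\label{thm:sketch}
There are constants $c,k_0>0$ such that the following holds for all integers $n,M,r,\Delta\ge1$ with $k=r(1+\log\Delta/\lambda)\ge k_0$. There is a random matrix in $\ZZ^{r\times n}$ with entries bounded by $\Delta$, together with an estimator, such that any adversary making at most $ck^2$ queries in $\{-M,\dots,M\}^n$ receives no wrong answer with probability at least $0.99$. The same holds for an $s$-bit linear sketch with $k=s/\lambda\ge k_0$.
\end{theorem}

An adversary that outputs a distribution as in Theorem~\ref{thm:main} obtains a wrong answer with probability close to $1/2$ by making one more query. It must therefore make $\Omega(k^2)$ queries against this sketch.

Put $\xi=(\beta-\alpha)/4$. Split the first $L\lceil L/\xi\rceil$ primes into $L$ groups of equal size. The largest of these primes, $P$, satisfies $\log P=O(\lambda)$. A \emph{sample} is a pair $(i,p)$, where $i$ is uniform in $[n]$ and $p$ is independently uniform in a specified group. Its \emph{test} on $x$ is the bit $\one[p\nmid x_i]$. A nonzero $x_i$ has at most $L$ prime divisors. So the mean of a test lies between $\|x\|_0/n-\xi$ and $\|x\|_0/n$.

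\begin{lemma}\label{lem:pack}
One integer row with entries bounded by $\Delta$ can determine the tests of $\Omega(1+\log\Delta/\lambda)$ independent samples, for all $x\in\{-M,\dots,M\}^n$.
\end{lemma}
\begin{proof}
For $b\le L$, take independent samples $(i_1,p_1),\dots,(i_b,p_b)$ from $b$ different groups. Their \emph{packet} is the linear form
\[
y=\sum_{j\le b}x_{i_j}\prod_{j'\ne j}p_{j'}.
\]
The primes are distinct, so $p_j\mid y$ if and only if $p_j\mid x_{i_j}$. The coefficients are nonnegative and sum to at most $bP^{b-1}\le(2P)^{b-1}$. Let $B=2M(2P)^L+1$, so that $\log B=O(L\lambda)$.

If $\Delta<B$, use one packet with $b=\min\{L,1+\lfloor\log\Delta/\log(2P)\rfloor\}$. In this case $\log\Delta/\lambda=O(L)$, so $b=\Omega(1+\log\Delta/\lambda)$.

If $\Delta\ge B$, take $h=\lfloor\log\Delta/\log B\rfloor$ independent packets $y_0,\dots,y_{h-1}$ of size $L$, and use the row $\sum_{j<h}B^jy_j$. Its coefficients sum to at most $B^h\le\Delta$. Since $|y_j|\le(B-1)/2$, the packets are the balanced base-$B$ digits of its value. The number of samples is $hL=\Omega(1+\log\Delta/\lambda)$.
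\end{proof}

The rest of the proof is the leave-one-out argument of Feldman and Steinke~\cite{FS18}; see also~\cite{Bla23}.

\begin{proof}[Proof of Theorem~\ref{thm:sketch}]
By Lemma~\ref{lem:pack}, the $r$ rows give the tests of $K=\Omega(k)$ independent samples $\omega_1,\dots,\omega_K$. For an $s$-bit sketch, we store $x_i\bmod p$ directly for $K=\lfloor s/\log_2P\rfloor$ samples. Let $\hat m(x)$ be the average of the tests, and let $\bar m(x)$ be its mean for fixed $x$.

The estimator answers $+1$ with probability $\sin^2\psi(\hat m(x))$. Here $\psi$ is $0$ up to $\alpha+\xi$, is $\pi/2$ from $\alpha+2\xi$ on, and is linear in between. If $\|x\|_0\le\alpha n$ then $\bar m(x)\le\alpha$, and if $\|x\|_0\ge\beta n$ then $\bar m(x)\ge\alpha+3\xi$. So an answer can be wrong only if $|\hat m(x)-\bar m(x)|>\xi$.

Fix the adversary's coins, and let $\Pi=(a_1,\dots,a_T)$ be the answers. Given $\omega_{-j}$ and $a_1,\dots,a_{t-1}$, the $t$-th query is fixed, and $a_t$ depends on $\omega_j$ only through one test. Changing that test changes $\psi$ by at most $\pi/(2\xi K)$. By Fact~\ref{f:bit},
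\[
I(\omega_j;a_t\mid\omega_{-j},a_1,\dots,a_{t-1})\le\big(\pi/(2\xi K)\big)^2.
\]
The chain rule and Fact~\ref{f:sum} give $I(\omega;\Pi)\le\pi^2T/(4\xi^2K)$.

Let $x^*$ be the first query that receives a wrong answer, or $0$ if there is none. It is a function of $\Pi$. Let $E$ be the event $|\hat m(x^*)-\bar m(x^*)|>\xi$. If $\omega$ and $\Pi$ were independent, Hoeffding's inequality would bound its probability by $2e^{-2\xi^2K}$. By Fact~\ref{f:event},
\[
\Pr[\text{some answer is wrong}]\le\Pr[E]\le\frac{\pi^2T/(4\xi^2K)+\log2}{2\xi^2K-\log2}.
\]
This is at most $0.01$ when $T\le ck^2$, $c$ is small and $k_0$ is large.
\end{proof}

\begin{remark}
When $\Delta\ge k$ and $r\ge10$, the estimator can be a deterministic function chosen in advance. Reserve five rows, with independent uniform entries in $[\Delta]$. Draw one uniform number for each possible value of these rows, and use it as the estimator's coin. Compare this with the game in which each distinct query has its own coin. That game is covered by Theorem~\ref{thm:sketch} and is independent of the five rows. The two games agree until two distinct queries collide in these rows, which has probability at most $T^2/\Delta^5\le1/k$.
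\end{remark}

\section{Attack Against Informed Responders}

An \emph{informed responder} knows $\varphi$, the adversary's algorithm and current state, and the entire past interaction. It may choose a new randomized rule for each query. Its only restriction is that it sees the current query only through $\varphi(x)$, and it learns the adversary's fresh coins only after answering. A fixed estimator is a special case, so Theorem~\ref{thm:sketch} applies to this model too.

\begin{theorem}\label{thm:informed}
For all $0<\alpha<\beta<1$ and $\eps>0$ there is a constant $C$ such that the following holds for $k\ge2$ and $s=k\lambda$. In each case below, there is an adversary with queries in $\{-M,\dots,M\}^n$ such that, against every linear sketch of width at most $k$ and every informed responder, with probability at least $1-\eps$ at least a $1/2-\eps$ fraction of the answers are wrong.
\begin{enumerate}
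\item[(a)] If $M\ge C\log^2k$ and $n\ge Ck$, it makes at most $Ck^2$ queries. If $M\ge Ck^{15}$, the queries can also be taken nonnegative.
\item[(b)] If $M\ge C$ and $n\ge Cs^{1+C/M}$, it makes at most $Cs^{2+C/M}$ queries.
\end{enumerate}
\end{theorem}

We keep the notation of Section~\ref{sec:pre}, and now put $\xi=\eps\gamma$.

\subsection{Constructing the Hard Input Distribution}

We identify a finitely supported signed measure on $\ZZ$ with a Laurent polynomial in a variable $u$. We write $\|\cdot\|_1$ for the sum of the absolute values of the coefficients. The construction uses a smooth low-pass kernel of de la Vall\'ee Poussin type.

\begin{lemma}\label{lem:moments}
There is a constant $C_\xi\ge1$ such that, for every integer $K\ge1$, there are distributions $P_0,P_1$ on the integers in $[-C_\xi K,C_\xi K]$ with the following properties. Each $P_b$ gives mass at least $1-\xi$ to the point $b$, and
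\[
P_1-P_0=(u-1)^Kw(u)\qquad\text{for a Laurent polynomial $w$ with }\|w\|_1\le C_\xi^K.
\]
\end{lemma}
\begin{proof}
Let $X=-(u-1)^2/(4u)$, which equals $\sin^2(\theta/2)$ at $u=e^{i\theta}$. For a small $\rho>0$, take a smooth $\psi:[0,1]\to[0,1]$ that is $1$ on $[0,\rho^2]$, is $0$ on $[4\rho^2,1]$, and has $|\psi'|\le\rho^{-2}$. The function $(e^{i\theta}-1)\psi(\sin^2(\theta/2))$ is supported on an arc of length $O(\rho)$. Both it and its derivative are bounded by $9$, so both have $L^2$ norm $O(\sqrt\rho)$.

The Bernstein polynomials
\[
\psi_R(X)=\sum_{j=0}^R\psi(j/R)\binom RjX^j(1-X)^{R-j}
\]
converge to $\psi$ uniformly on $[0,1]$, together with their first derivatives. So for $R\ge R_0(\rho)$, the same $L^2$ bounds hold on the unit circle for the Laurent polynomial $p=(u-1)\psi_R(X)$. Parseval's identity and Cauchy--Schwarz give $\|p\|_1=O(\sqrt\rho)$. Fix $\rho$ so that this is at most $\xi$, and let $R=R_0+\lceil K/\rho^2\rceil$.

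The coefficients of $p$ are real, sum to zero, and are supported on $[-R,R+1]$. Its positive and negative parts $p_+$ and $p_-$ thus have the same mass $\mu\le\xi/2$. Put
\[
P_0=\frac{1+p_+}{1+\mu},\qquad P_1=\frac{u+p_-}{1+\mu},\qquad\text{so that}\qquad P_1-P_0=\frac{(u-1)(1-\psi_R(X))}{1+\mu}.
\]
Since $\psi(j/R)=1$ for $j\le K$, we have $1-\psi_R(X)=X^Kh(X)$ for a polynomial $h$ with $0\le h\le2^R$ on $[0,1]$. The required factorization holds with
\[
w=\frac{u-1}{1+\mu}\Big(\frac{1-u}{4u}\Big)^Kh(X).
\]
This polynomial has $O(R)$ terms and is bounded by $2^R$ on the unit circle. Hence $\|w\|_1=O(R2^R)\le C_\xi^K$.
\end{proof}

\subsection{Bounding the Total Variation Distance}

\begin{lemma}\label{lem:tv}
Fix $J$, and let $i\notin\calS$ be free. Let $Z^*$ be the sum of $K$ independent copies of $Z$, and let $X_b\sim P_b$ be independent of $Z^*$. Then
\[
\TV(Z^*+QX_0c_i,\;Z^*+QX_1c_i)\le(2C_\xi\delta)^K.
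\]
\end{lemma}
\begin{proof}
We work with finitely supported signed measures on $G$ under convolution. This product is commutative, and $\|\cdot\|_1$ is submultiplicative. Let $\mu$ be the law of $Z$, and substitute the point mass at $Qc_i$ for $u$. The difference of the two laws is
\[
\mu^K(u-1)^Kw(u)=\big(\mu\cdot(u-1)\big)^Kw(u).
\]
Here $\|\mu\cdot(u-1)\|_1=2\TV(Z,Z+Qc_i)\le2\delta$, and $\|w(u)\|_1\le C_\xi^K$.
\end{proof}

\subsection{Tracing the Significant Coordinates}

Let $\nu^*,D_0,D_1$ be distributions on $\{-M,\dots,M\}$. Suppose that $D_0$ is nonzero with probability at most $\xi$, and that $D_1$ is zero with probability at most $\xi$. Let $Z^*$ be the sketch of independent $\nu^*$ values on $J$. The attack in Figure~\ref{fig:informed} uses the score of Tardos~\cite{Tar08} in the interactive form of Steinke and Ullman~\cite{SU15}.

\begin{figure}[ht]
\begin{framed}
Let $T=\lceil40N^2/\eps^4\rceil$ and $h=\sqrt{T/\xi}$. Draw $J$. Every free coordinate starts active, with score $0$. Repeat $T$ times:
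\begin{enumerate}
\item With probability $1-\eps$, draw $p$ uniformly from $\{0,1\}$. Otherwise, draw $p\in(0,1)$ with density $1/(\pi\sqrt{p(1-p)})$.
\item For each active $i$, draw a bit $b_i$ with mean $p$, and then $x_i\sim D_{b_i}$. Set the other free coordinates to $0$. Draw fresh $x_j\sim\nu^*$ for $j\in J$.
\item Query $x$ and receive $a$.
\item If $0<p<1$, add $a(b_i-p)/\sqrt{p(1-p)}$ to the score of each active $i$. Deactivate every coordinate whose score is at least $h$.
\end{enumerate}
\end{framed}
\caption{One run of the attack against an informed responder.}\label{fig:informed}
\end{figure}

\begin{lemma}\label{lem:trace}
There is a constant $c_0=c_0(\eps,\gamma)>0$ with the following property. Suppose that $\E|\calS|\le\xi N$. Suppose also that, for every $J$ and every free $i\notin\calS$,
\[
\TV(Z^*+X_0c_i,\;Z^*+X_1c_i)\le c_0/N^3,\qquad\text{where }X_b\sim D_b.
\]
Then the expected fraction of wrong answers in one run is at least $1/2-9\eps$.
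\end{lemma}
\begin{proof}
We may view a round as follows. First $p$ and the bits are drawn, then the sketch value is drawn, and then the responder answers. Finally, $x$ is drawn from its conditional law and revealed. Define an \emph{ideal game} by changing only the law of the sketch value: it is computed as if every active $i\notin\calS$ were drawn from $D_0$. (If the value is impossible in the real game, an arbitrary $x$ is revealed.) Replacing one coordinate at a time shows that the two games are within total variation distance $TN\cdot c_0/N^3$. This is at most $\xi$ for small $c_0$. We first analyze the ideal game.

\emph{Soundness.} Given the past, each score increment has second moment at most $1$. For $i\notin\calS$, the bit $b_i$ is independent of $a$ given $p$ and the past, so the score of $i$ is a martingale. By Kolmogorov's maximal inequality, it reaches $h$ with probability at most $T/h^2=\xi$. The expected number of deactivated coordinates is thus at most $\E|\calS|+\xi N\le2\xi N$.

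\emph{Completeness.} Given the past, let $\chi_t(p)$ be the expected answer in round $t$. It is the mean of a fixed function of the bits of the active significant coordinates, which are independent with mean $p$. Differentiating in $p$ gives
\[
\E\Big[a\sum_{\text{active }i\in\calS}\frac{b_i-p}{\sqrt{p(1-p)}}\ \Big|\ p\Big]=\sqrt{p(1-p)}\;\chi_t'(p).
\]
So the total score of $\calS$ has expected increment $\eps(\chi_t(1)-\chi_t(0))/\pi$. A final score is at most $h$ plus its largest absolute increment. Given $J$, that increment has mean at most $\sqrt T\le h$. Therefore
\[
\frac1T\sum_t\E[\chi_t(1)-\chi_t(0)]\le\frac{2\pi h\,\E|\calS|}{\eps T}\le\frac{2\pi N}{\eps\sqrt T}\le\eps.
\]
In a uniformly random round, the event that $p\in\{0,1\}$ and $a\ne2p-1$ thus has probability at least $(1-\eps)(\frac12-\frac\eps4)$.

In the real game, this probability is smaller by at most $\xi\le\eps/4$, so it is at least $\frac12-\eps$. The expected number of deactivated coordinates is at most $3\xi N$. When $p=0$, the expected number of nonzero free coordinates is at most $\xi N$. When $p=1$, the expected number of zero free coordinates is at most $4\xi N$. By Markov's inequality, the query fails to be sparse or dense, respectively, with probability at most $8\xi/\gamma=8\eps$. The lemma follows.
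\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:informed}]
We choose parameters that satisfy Lemma~\ref{lem:trace}. Let $\nu^*$ be the $K$-fold convolution of $\nu$, and let $D_b$ be $P_b$ scaled by $Q$. By Lemma~\ref{lem:tv}, it is enough that all values are bounded by $M$, that $\E|\calS|\le\xi N$, and that $N^3(2C_\xi\delta)^K\le c_0$.

For (a), use Lemma~\ref{lem:mask}(b) with $\delta=M^{-1/5}$ and $N=\lceil24k/(\gamma\xi)\rceil$. For large $C$ we have $2C_\xi\delta\le1/2$, so $K=\lceil\log_2(N^3/c_0)\rceil=O(\log k)$ suffices. All values are at most $C_\xi K\sqrt M\le M$ in magnitude. If $M\ge Ck^{15}$, then already $\delta\le c_0/N^3$. In that case we can instead take $\nu^*=\nu$, and let $D_0$ and $D_1$ be the point masses at $0$ and $Q$. These queries are nonnegative.

For (b), use Lemma~\ref{lem:mask}(a) with
\[
K=\lfloor M/C_\xi\rfloor\ge12,\qquad\delta=c_1s^{-6/K},\qquad N=\lceil4s/(\gamma\xi\delta^2)\rceil=O(s^{1+12/K}),
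\]
where $c_1<1$ is a small constant. All values are at most $C_\xi K\le M$ in magnitude. Since $\delta^{K-6}\le\delta^{K/2}=c_1^{K/2}s^{-3}$, we have
\[
N^3(2C_\xi\delta)^K\le\Big(\frac5{\gamma\xi}\Big)^3(2C_\xi\sqrt{c_1})^K\le c_0.
\]

In both cases, one run makes $O(N^2)$ queries. Perform $O(\eps^{-2}\log(1/\eps))$ runs, each with a fresh mask. Lemma~\ref{lem:trace} applies to each run given the earlier ones. By Azuma's inequality, the overall fraction of wrong answers is at least $1/2-10\eps$ with probability at least $1-\eps$. We replace $\eps$ by $\eps/10$.
\end{proof}

\end{document}
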